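\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\aut}{\mathrm{Aut}(F_n)}
\newcommand{\saut}{\mathrm{SAut}(F_n)}
\newcommand{\out}{\mathrm{Out}(F_n)}
\newcommand{\sout}{\mathrm{SOut}(F_n)}
\newcommand{\outm}{\mathrm{Out}(F_m)}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}{Corollary}
\renewcommand{\thecorA}{\Alph{corA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
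\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp bound for maps $\out\to\outm$]{Eigenvalues of transvections and a sharp bound for maps between outer automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $n\ge 6$ and $n\ne m<2^n-2$, then every homomorphism $\out\to\outm$ has image of order at most two. The bound is sharp; earlier bounds were quadratic in $n$. To prove it, we show that transvections act unipotently in every complex representation of $\saut$ of dimension less than $2^n-2$, and that a non-trivial map $\sout\to\outm$ under which they act unipotently on homology can exist only if $m=n$. It also follows that the least index of a proper subgroup of $\saut$ is $2^n-1$ when $n\ge 6$.
\end{abstract}
\maketitle

\section{Introduction}

The groups $\GL(n,\Z)$ form an increasing sequence, and so do the groups $\aut$. The outer automorphism groups $\out$ do not, and homomorphisms between two of them are scarce. Bridson and Vogtmann \cite[Question 20]{BVsurvey} asked for which $m$ there is an embedding $\out\hookrightarrow\outm$. A more basic question comes first: \emph{what is the least $m\neq n$ for which some homomorphism $\out\to\outm$ fails to factor through $\det\colon\out\to\Z/2$?} In this article we answer the latter question for all $n\ge 6$.

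Embeddings can be obtained from finite covers of graphs. Extending work of Bogopolski and Puga \cite{BP}, Bridson and Vogtmann \cite{BV} embedded $\out$ in $\outm$ for $m=r^n(n-1)+1$, where $r>1$ is coprime to $n-1$. The known obstructions apply in a much smaller range. Khramtsov \cite{Kh90} ruled out embeddings when $m=n+1$. Bridson and Vogtmann proved that all homomorphisms factor through $\det$ if $n\ge3$ and $m<n$ \cite{BV03}, and also if $n>8$ and $n<m\le 2n$, with $2n-2$ in place of $2n$ when $n$ is odd \cite[Theorem C]{BV}. Kielak \cite{Kielak} obtained this conclusion for $n\ge 6$ and $n\ne m<\binom n2$, and showed that the image is finite if $n\geq 6$ is even and $\binom n2\le m<\binom{n+1}2$; Baumeister, Kielak and Pierro later refined his results \cite{BKP}. To our knowledge, no bound growing faster than quadratically has been proved before.

We write $\saut$ and $\sout$ for the kernels of $\det$ in $\aut$ and $\out$.

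\begin{thmA}\label{t:main}
Let $n\ge 6$. If $m\ne n$ and $m<2^n-2$, then every homomorphism $\sout\to\outm$ is trivial, and hence every homomorphism $\out\to\outm$ factors through $\det\colon\out\to\Z/2$.

For every $m\ge 2^n-2$ there is a homomorphism $\out\to\outm$ with image isomorphic to $\SL(n,\Z/2)$.
\end{thmA}

For even $n$, this shows that the smallest embedding constructed in \cite{BV} is optimal to within a factor of $n$.

\begin{corA}\label{c:embed}
Let $e(n)$ be the least $m>n$ such that $\out$ embeds in $\outm$. Then $e(n)\ge 2^n-2$ for all $n\ge 6$. If in addition $n$ is even, then
$$2^n-2\le e(n)\le 2^n(n-1)+1 .$$
\end{corA}

The proof of Theorem \ref{t:main} has two halves, both concerned with the eigenvalues of the Nielsen transvections $a_i\mapsto a_ia_j$ and $a_i\mapsto a_ja_i$. The first half is a statement about arbitrary linear representations.

\begin{thmA}\label{t:unipotent}
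If $n\ge 6$, then transvections act unipotently in every complex representation of $\saut$ of dimension less than $2^n-2$.
\end{thmA}

This bound is also sharp. Representations of $\aut$ of dimension at most $2n-2$ were studied by Potapchik and Rapinchuk \cite{PR}, and those of $\out$ of dimension less than $\binom{n+1}2$ by Kielak \cite{Kielak}. For permutation representations, Baumeister, Kielak and Pierro \cite{BKP} proved an exponential lower bound on the size of a set on which $\saut$ can act non-trivially, and left open the problem of finding the exact minimum; see also \cite{Spector}. Theorem \ref{t:unipotent} solves that problem for $n\ge6$.

\begin{corA}\label{c:index}
If $n\ge 6$, then the least index of a proper subgroup of $\saut$, or of $\sout$, is $2^n-1$.
\end{corA}

In the second half of the proof there is no restriction on $m$.

\begin{thmA}\label{t:rigid}
Let $n\ge 6$ and let $\phi\colon\sout\to\outm$ be a non-trivial homomorphism. If the images of the transvections act unipotently on $H_1(F_m;\Q)$, then $m=n$.
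\end{thmA}

To prove this, we first use Feighn and Handel's description of the abelian subgroups of $\outm$ \cite{FH} to show that two commuting groups generated by unipotent elements cannot both act non-trivially on a composition factor of $H_1(F_m;\C)$. This forces $H_1(F_m;\Q)$ to be a sum of trivial modules, copies of $H_1(F_n;\Q)$ and copies of its dual. We then follow the strategy of \cite{BV} and \cite{Kielak}: we realize a large finite subgroup on a graph of genus $m$, and compare the geometry of the action with its effect on homology.

Finally, \cite[Theorem A]{BV} determines the abelian covers of a graph of genus $n$ to which the action of $\out$ lifts. The proof of Theorem \ref{t:unipotent} allows us to treat all covers, normal or not, whose degree is below a constant multiple of $3^n$. Identify $F_n$ with the group of inner automorphisms, and call a subgroup $N<F_n$ \emph{liftable} if there is a subgroup $E<\aut$ that maps onto $\out$ and satisfies $E\cap F_n=N$. Such an $E$ gives a map $\out\cong E/N\to\mathrm{Out}(N)$. A characteristic subgroup $N$ is liftable precisely when $\aut/N\to\out$ splits.

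\begin{thmA}\label{t:covers}
Let $n\ge 6$ and let $N<F_n$ be a proper subgroup of index less than $7\cdot 3^{n-4}$. Then $N$ is liftable if and only if $n$ is even and $N$ is the kernel of $F_n\to H_1(F_n;\Z/2)$.
\end{thmA}

There are related results for mapping class groups. De Pool \cite{dePool} has classified the homomorphisms between pure mapping class groups in an exponential range of genera, and the condition that we isolate in Definition \ref{d:local} is a close relative of the one that defines Brevidelli's order-2 unipotent representations \cite{Brevidelli}. We make no use of these results.

\section{Theorem \ref{t:main}: Reduction and discussion}

\subsection{The reduction to Theorems \ref{t:unipotent} and \ref{t:rigid}}

\begin{proof}[Proof of Theorem \ref{t:main}]
A homomorphism $\phi\colon\sout\to\outm$ makes $H_1(F_m;\C)$ into a representation of $\saut$ of dimension $m$. If $m<2^n-2$, then transvections act unipotently by Theorem \ref{t:unipotent}. If also $m\ne n$, then $\phi$ is trivial by Theorem \ref{t:rigid}.

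For the second assertion, consider the graph with two vertices joined by $2^n-1$ edges, indexed by the non-zero elements of $H_1(F_n;\Z/2)$. It has genus $2^n-2$. The quotient $\SL(n,\Z/2)$ of $\out$ acts on it by permuting the edges, and the action on homology is faithful. Attaching fixed loops at a vertex gives examples of every larger genus.
\end{proof}

The homology of this graph shows that Theorem \ref{t:unipotent} is sharp. Corollary \ref{c:embed} follows from Theorem \ref{t:main} and the case $r=2$ of the embeddings in \cite{BV}.

\begin{proof}[Proof of Corollary \ref{c:index}]
Suppose that $\saut$ acts on a set with at most $2^n-2$ elements. The permutation representation is the sum of a trivial line and a representation of dimension less than $2^n-2$. Each transvection therefore acts as a unipotent matrix of finite order, that is, trivially. Since transvections generate $\saut$, the action is trivial. On the other hand, $\sout$ acts transitively on the $2^n-1$ non-zero elements of $H_1(F_n;\Z/2)$.
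\end{proof}

\begin{remark}
Theorem \ref{t:main} is false for $n=4$, because $\SL(4,\Z/2)\cong A_8$ embeds in $\mathrm{Out}(F_7)$. Our arguments do not settle the case $n=5$, nor do they determine the exact value of $e(n)$.
\end{remark}

\subsection{Notation}

Fix a basis $a_1,\dots,a_n$ of $F_n$, where $n\ge 6$ from now on. Automorphisms act on the left. For $i\ne j$ we define
$$\rho_{ij}\colon a_i\mapsto a_ia_j,\qquad \lambda_{ij}\colon a_i\mapsto a_ja_i,\qquad \e_i\colon a_i\mapsto a_i^{-1},$$
each fixing the other basis elements. The $\rho_{ij}$ and $\lambda_{ij}$ are the \emph{transvections}. We use the same symbols for their images in $\out$ and for the operators by which they act in a representation. The following relations can be checked on the basis.

\begin{itemize}
\item[(R1)] If $k\notin\{i,j\}$ and $l\ne i$, then each of $\rho_{ij},\lambda_{ij}$ commutes with each of $\rho_{kl},\lambda_{kl}$. Also, $\rho_{ij}$ commutes with every $\lambda_{il}$.
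\item[(R2)] If $i,j,k$ are distinct, then $\rho_{ij}^{-1}\rho_{jk}\rho_{ij}=\rho_{ik}\rho_{jk}$ and $\lambda_{ij}^{-1}\lambda_{jk}\lambda_{ij}=\lambda_{ik}\lambda_{jk}$.
\item[(R3)] Conjugation by $\e_i\e_j$ exchanges $\rho_{ij}$ and $\lambda_{ij}$. If $k\notin\{i,j\}$, then conjugation by $\e_j\e_k$ inverts both of them.
\item[(R4)] The product $\prod_{i\ne j}\rho_{ij}\lambda_{ij}^{-1}$, with $j$ fixed, is the inner automorphism $w\mapsto a_j^{-1}wa_j$. In particular it is trivial in $\out$.
\end{itemize}

For $I\subset\{1,\dots,n\}$, let $\G_I$ be the group generated by the transvections with both indices in $I$. By Nielsen's theorem it is the special automorphism group of the free factor $\langle a_i: i\in I\rangle$. Thus it contains the even permutations of this part of the basis, and the elements $\e_i\e_j$ with $i,j\in I$. By (R2) it is perfect if $|I|\ge 3$. Using even permutations and (R3), one sees that all transvections are conjugate in $\saut$.

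\section{Proof of Theorem \ref{t:unipotent}: The eigenvalues of a transvection}

We first show that an eigenvalue other than $\pm1$ forces the dimension to be at least a constant multiple of $3^n$. In the spirit of Landazuri and Seitz \cite{LS}, we do this by counting the weights of an abelian group generated by transvections. We then show that, in small dimensions, the semisimple parts of the $\rho_{ij}$ define a representation of $\SL(n,\Z/2)$.

\subsection{A counting argument}

Two functions on a finite set $\Omega$ have \emph{the same distribution}, written $f\sim g$, if they take each value the same number of times.

\begin{definition}
Let $\Lambda$ be an abelian group. A family of functions $x_1,\dots,x_r\colon\Omega\to\Lambda$ is \emph{balanced} if, for all $i\ne j$,
$$\big(x_j,\ (x_k)_{k\ne i,j}\big)\ \sim\ \big(x_i+x_j,\ (x_k)_{k\ne i,j}\big).$$
\end{definition}

If $x_1,\dots,x_r$ is balanced, then so is $2x_1,\dots,2x_r$, and so is the restriction of $x_1,\dots,x_{r-1}$ to each fibre $\Omega_u=x_r^{-1}(u)$. We write $x_I=\sum_{i\in I}x_i$.

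\begin{lemma}\label{l:moves}
Let $x_1,\dots,x_r$ be a balanced family with $r\ge3$.
\begin{enumerate}
\item If $x_i\ne0$ and $x_j=0$ at some point $\omega$, then there is a point at which $x_i=-x_j\ne 0$ and the other $x_k$ have the same values as at $\omega$.
\item If $I$ and $J$ are disjoint and non-empty, then $(x_I,x_J)\sim(x_r,x_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the points at which the $x_k$ with $k\ne i,j$ have the same values as at $\omega$. As many of them satisfy $x_j=0$ as satisfy $x_i+x_j=0$. This remains true when we discard those with $x_i=x_j=0$.

(2) By definition, the distribution of $(x_I,x_J)$ is unchanged if an index outside $I\cup J$ is added to $I$ or to $J$. So we may assume that $I$ and $J$ are singletons. For distinct $i,j,l$ we have $(x_j,x_l)\sim(x_i+x_j,x_l)\sim(x_i,x_l)$, and similarly in the second place. As $r\ge3$, these moves connect any two ordered pairs of distinct indices.
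\end{proof}

\begin{proposition}\label{p:count}
Let $x_1,\dots,x_r\colon\Omega\to\Lambda$ be a balanced family with $r\ge3$. If some $2x_i$ is not identically zero, then $|\Omega|\ge 7\cdot3^{r-3}$.
\end{proposition}

\begin{proof}
Applying Lemma \ref{l:moves}(1) repeatedly to $2x_1,\dots,2x_r$, we find a point $\omega$ at which $2x_i\ne0$ for every $i$. We argue by induction on $r$.

Let $r=3$. We claim that at some point the three values are non-zero and not all equal. If $\omega$ is not such a point, then its values are $(z,z,z)$ with $2z\ne0$. By Lemma \ref{l:moves}(2), some point has values $(z,v,2z)$. If $v\ne0$ this point will do. If $v=0$, then Lemma \ref{l:moves}(1) gives a point with values $(z,y,-y)$, where $y\ne0$, and these are not all equal because $2z\ne0$. This proves the claim.

After renumbering the functions, we have a point with non-zero values $(a,b,c)$ and $a\ne b$. The pair $(x_3,x_1)$ takes the value $(c,a)$, and by Lemma \ref{l:moves}(2) it also takes the values $(a,c)$, $(b,c)$ and $(a+b,c)$. So $x_1$ is not identically zero on $\Omega_u$ for $u\in\{a,b,a+b,c\}$. On each fibre we have $x_1\sim x_1+x_2\sim x_2$, so the values of $x_1$ there sum to zero. Hence $|\Omega_u|\ge2$ for these $u$.

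If $|\Omega_c|=2$, then the values of $x_1$ on $\Omega_c$ are $a$ and $-a$. Since $x_2\sim x_1$ there, $b=-a$. But then $x_1+x_2$ takes the value $0$ on $\Omega_c$ and $x_1$ does not, a contradiction. Thus $|\Omega_c|\ge3$. The elements $a,b,a+b$ are distinct, so at least two of them differ from $c$, and $|\Omega|\ge 3+2+2=7$.

Now let $r\ge4$, and let $a,b,c,d$ be the first four values at $\omega$. The sums $a+b$, $a+c$ and $b+c$ cannot all vanish, since $2a\ne0$; say $b+c\ne0$. Then $a$, $a+b$ and $a+b+c$ are distinct. If $u$ is any one of them, then $(x_r,x_1)$ takes the value $(u,d)$ by Lemma \ref{l:moves}(2), so $2x_1$ is not identically zero on $\Omega_u$. By induction, each of these three fibres has at least $7\cdot3^{r-4}$ elements.
\end{proof}

\begin{corollary}\label{c:pm1}
In a complex representation $V$ of $\saut$ of dimension less than $7\cdot3^{n-4}$, every eigenvalue of every transvection is $\pm1$.
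\end{corollary}

\begin{proof}
Choose a basis $\Omega$ of $V$ in which the commuting operators $\rho_{1n},\dots,\rho_{n-1,n}$ are triangular, and let $x_i\colon\Omega\to\C^\times$ list the diagonal entries of $\rho_{in}$. By (R1) and (R2), for distinct $i,j<n$, conjugation by $\rho_{ij}$ carries $\rho_{jn}$ to $\rho_{in}\rho_{jn}$ and fixes $\rho_{kn}$ for $k\ne i,j$. Conjugate tuples of commuting operators have the same joint eigenvalues, with multiplicity. So $x_1,\dots,x_{n-1}$ is a balanced family with values in the multiplicative group $\C^\times$. By Proposition \ref{p:count}, each $x_i^2$ is identically $1$.
\end{proof}

\subsection{The semisimple parts}

Let $V$ be a complex representation of $\saut$ of dimension less than $2^n-2$. Since $2^n-2<7\cdot3^{n-4}$ for $n\ge6$, Corollary \ref{c:pm1} applies. Let $s_{ij}$ and $t_{ij}$ be the semisimple parts of $\rho_{ij}$ and $\lambda_{ij}$ in the multiplicative Jordan decomposition; thus $s_{ij}^2=t_{ij}^2=1$. Recall that the semisimple part of an operator is a polynomial in that operator, and that taking semisimple parts respects conjugation and products of commuting operators.

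\begin{lemma}\label{l:z}
For each $k$, the operator $s_{ik}t_{ik}$ does not depend on $i$.
\end{lemma}

\begin{proof}
By symmetry we may take $k=n$. Put $r=n-1$. The commuting operators $s_{in},t_{in}$ define a representation of $P=(\Z/2)^{2r}$ on $V$. We regard the elements of $P$ as pairs $(I,J)$ of subsets of $\{1,\dots,r\}$, acting as $\prod_{i\in I}s_{in}\prod_{j\in J}t_{jn}$. The character $\chi$ of this representation is given by
$$\chi(I,J)=\tr(w),\qquad\text{where } w=\prod_{i\in I}\rho_{in}\prod_{j\in J}\lambda_{jn}^{-1}.$$
Writing $I(l),J(l)\in\{0,1\}$ for the indicator functions, we have $w(a_l)=a_n^{-J(l)}a_la_n^{I(l)}$.

Suppose that $I\ne J$ and choose $i$ in exactly one of these sets. Put $b=a_i$ if $i\in I$ and $b=a_i^{-1}$ if $i\in J$, so that $w(b)=ba_n$. Let $\theta\in\saut$ fix $a_i$ and $a_n$ and send $a_l$ to $b^{J(l)}a_lb^{-I(l)}$ for $l\ne i,n$. Then $w$ fixes $\theta(a_l)$ for all $l\ne i$, and $\theta^{-1}w\theta$ is $\rho_{in}$ or $\lambda_{in}^{-1}$. Since all transvections are conjugate and have eigenvalues $\pm1$, it follows that $\chi$ has the constant value $c=\tr(\rho_{12})$ outside the subgroup $P_0=\{(I,I)\}$.

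The multiplicity in $V$ of a non-trivial character $\psi\colon P\to\{\pm1\}$ is therefore
$$\frac1{|P|}\sum_{g\in P}(\chi(g)-c)\psi(g)=\frac1{|P|}\sum_{g\in P_0}(\chi(g)-c)\psi(g),$$
which depends only on the restriction of $\psi$ to $P_0$. So if a non-trivial character of $P_0$ occurs in $V$, then all $2^r$ of its extensions to $P$ occur. As $\dim V<2\cdot2^r$, at most one non-trivial character of $P_0$ occurs. If there is one, it is invariant under the even permutations of $a_1,\dots,a_r$. Thus every character of $P_0$ occurring in $V$ takes the same value on all of the elements $(\{i\},\{i\})$, and these elements act by the same operator.
\end{proof}

\begin{lemma}\label{l:steinberg}
The operators $s_{ij}$ satisfy the Steinberg relations
$$s_{ij}^2=1,\qquad [s_{ij},s_{kl}]=1\ \ (j\ne k,\ i\ne l),\qquad [s_{ij},s_{jk}]=s_{ik}\ \ (i,j,k\text{ distinct}).$$
\end{lemma}

\begin{proof}
For the second relation it suffices to show that $\rho_{ij}$ commutes with $s_{kl}$. This is clear if $(k,l)=(i,j)$, and follows from (R1) if $k\ne i$. If $k=i$ and $l\ne j$, choose $p\notin\{i,j,l\}$. By Lemma \ref{l:z} we have $s_{il}=s_{pl}t_{pl}t_{il}$, and by (R1) each of the three factors commutes with $\rho_{ij}$.

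For the third relation, take semisimple parts in (R2) to get
$$\rho_{ij}^{-1}s_{jk}\rho_{ij}=s_{ik}s_{jk}.$$
Since $s_{ik}$ commutes with $\rho_{ij}$ and $s_{ik}^2=1$, it follows that $s_{jk}$ commutes with $\rho_{ij}^2$. The operator $\rho_{ij}^2$ is unipotent, and the unipotent part of $\rho_{ij}$ is $\exp(\frac12\log\rho_{ij}^2)$, which therefore also commutes with $s_{jk}$. So the displayed equation reduces to $s_{ij}s_{jk}s_{ij}=s_{ik}s_{jk}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unipotent}]
By a theorem of Steinberg \cite[\S6]{Steinberg}, the relations of Lemma \ref{l:steinberg} present the simple group $\SL(n,\Z/2)$. Hence the $s_{ij}$ define a representation of this group on $V$. For $n\ge5$, the least dimension of a non-trivial complex representation of $\SL(n,\Z/2)$ is $2^n-2$, by Tiep and Zalesskii \cite{TZ}. Thus $s_{ij}=1$, and the transvections are unipotent.
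\end{proof}

\section{Theorem \ref{t:rigid}: The action on homology}

In this section we determine the $\sout$-module $H_1(F_m;\Q)$ under the hypothesis of Theorem \ref{t:rigid}.

\subsection{Commuting subgroups of $\outm$}

We need the following part of the disintegration theorem of Feighn and Handel. The maps $f_{\mathbf a}$ are constructed in \cite[\S6]{FH}, where (1) is part of their definition, and (2) is \cite[Theorem 7.2]{FH}. A summary can be found in \cite[\S6.2]{HM}.

\begin{theorem}[Feighn--Handel]\label{t:FH}
Let $m\ge2$ and let $A<\outm$ be abelian. There exist a finite graph $G$ with $\pi_1G$ identified with $F_m$, a cellular homotopy equivalence $f\colon G\to G$, a filtration $\emptyset=G_0\subset\dots\subset G_d=G$ by subgraphs with $f(G_j)\subset G_j$, and a family of homotopy equivalences $f_{\mathbf a}\colon G\to G$ with the following properties.
\begin{enumerate}
\item For each $\mathbf a$ and $j$ there is an integer $k\ge0$ such that, for every edge $E$ of $G_j$ not in $G_{j-1}$, the path $f_{\mathbf a}(E)$ is obtained by tightening $f^k(E)$ rel endpoints.
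\item The group generated by the outer automorphisms that the $f_{\mathbf a}$ represent contains a subgroup $A_0$ of finite index in $A$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l:cyclic}
If an abelian subgroup $A<\outm$ acts on a one-dimensional subquotient of $H_1(F_m;\C)$ by the character $\chi$, then $\chi(A)$ is virtually cyclic.
\end{lemma}

\begin{proof}
We may assume that $m\ge2$. In the notation of Theorem \ref{t:FH}, the subspaces $H_1(G_j;\C)$ of $H_1(F_m;\C)$ are invariant under $f$ and the $f_{\mathbf a}$, hence under $A_0$. The quotient $H_1(G_j;\C)/H_1(G_{j-1};\C)$ embeds naturally in the space of relative cellular chains $C_1(G_j,G_{j-1};\C)$, on which each $f_{\mathbf a}$ acts as a power of $f$, by (1). So $A_0$ acts on this quotient through a cyclic group. By the Jordan--H\"older theorem, $\chi|_{A_0}$ occurs in one of these quotients, so $\chi(A_0)$ is cyclic.
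\end{proof}

\begin{proposition}\label{p:notensor}
Let $\G_1$ and $\G_2$ be commuting subgroups of $\outm$, each generated by elements that act unipotently on $H_1(F_m;\C)$. Then on each composition factor of the $(\G_1\times\G_2)$-module $H_1(F_m;\C)$, at least one of the two groups acts trivially.
\end{proposition}

\begin{proof}
A composition factor has the form $U_1\otimes U_2$, where $U_i$ is an irreducible $\G_i$-module. Suppose that neither $U_i$ is trivial, and choose $u_i\in\G_i$ acting on $U_i$ as a non-trivial unipotent operator. By Burnside's theorem the image of $\G_i$ spans $\mathrm{End}(U_i)$, so there exists $h_i\in\G_i$ with $\tr_{U_i}((u_i-1)h_i)\ne0$. Thus
$$p_i(k)=\tr_{U_i}(u_i^kh_i)$$
is a non-constant polynomial in $k$. Since $p_1$ is unbounded, we can fix $g\in\G_1$ with an eigenvalue $\alpha$ on $U_1$ such that $|\alpha|>1$.

Let $\beta$ be an eigenvalue on $U_2$ of an arbitrary element $h\in\G_2$. The tensor product of eigenvectors for $\alpha$ and $\beta$ spans a line invariant under the abelian group $\langle g,h\rangle$. By Lemma \ref{l:cyclic}, $\beta^q=\alpha^p$ for some integers $p$ and $q\ge1$. Write $p=jq+p'$ with $0\le p'<q$, and put $\gamma=\beta\alpha^{-j}$. Both $\alpha$ and $\beta$ are eigenvalues of matrices in $\GL(m,\Z)$, so they are algebraic units of degree at most $m$. Hence $\gamma$ is an algebraic integer of degree at most $m^2$. Since $\gamma^q=\alpha^{p'}$, the Galois conjugates of $\gamma$ are bounded in modulus by the largest modulus of a conjugate of $\alpha$. There are only finitely many algebraic integers satisfying these two bounds. We conclude that there is a finite set $\Phi\subset\C^\times$ such that every eigenvalue on $U_2$ of every element of $\G_2$ has the form $\gamma\alpha^j$ with $\gamma\in\Phi$ and $j\in\Z$.

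Now consider $h=u_2^kh_2$ for $1\le k\le T$. The matrix entries of $h$ and $h^{-1}$ are polynomials in $k$, so the eigenvalues $\gamma\alpha^j$ of $h$ satisfy $|j|=O(\log T)$. There are therefore only $O((\log T)^m)$ distinct numbers among $p_2(1),\dots,p_2(T)$. But a non-constant polynomial $p_2$ takes at least $T/\deg p_2$ values on this range. For large $T$ this is a contradiction.
\end{proof}

\subsection{Local modules}

\begin{definition}\label{d:local}
A finite-dimensional representation $V$ of $\sout$ over $\Q$ is \emph{local} if the transvections act unipotently and $(g-1)(h-1)=0$ on $V$ whenever $g\in\G_I$, $h\in\G_J$ and $I\cap J=\emptyset$.
\end{definition}

The dual of a local module is local. It is enough to check the equation when $g$ and $h$ are transvections: in the group ring, $g-1$ lies in both the left ideal and the right ideal generated by the elements $\tau-1$, where $\tau$ runs over the transvections generating $\G_I$, and similarly for $h-1$.

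\begin{proposition}\label{p:local}
Let $\sout$ act on $V=H_1(F_m;\Q)$ through a homomorphism to $\outm$. If the transvections act unipotently, then $V$ is local.
\end{proposition}

\begin{proof}
We may extend scalars to $\C$. Let $g$ and $h$ be transvections with disjoint pairs of indices. Since $n\ge6$, there are disjoint sets $I,J$ of size three with $g\in\G_I$ and $h\in\G_J$. By (R3) there is an involution $\e\in\G_J$ with $\e h\e=h^{-1}$.

Let $V^-$ be the $(-1)$-eigenspace of $\e$. A composition series for $V$ as a $(\G_I\times\G_J)$-module induces a $\G_I$-invariant filtration of $V^-$, whose successive quotients are the $(-1)$-eigenspaces of $\e$ in the composition factors. If such an eigenspace is non-zero, then $\G_J$ acts non-trivially on the factor, so $\G_I$ acts trivially on it by Proposition \ref{p:notensor}. Thus the image of $\G_I$ in $\GL(V^-)$ is nilpotent. As $\G_I$ is perfect, this image is trivial.

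It follows that $(\e-1)(g-1)=(g-1)(\e-1)=0$, so $\e$ acts trivially on the $\G_J$-module $(g-1)V$. On this module we therefore have $h=h^{-1}$. Being unipotent, $h$ acts trivially on it.
\end{proof}

\subsection{Classification of local modules}

Let $H=H_1(F_n;\Q)$. The decomposition into eigenspaces of sign changes that we use in the next proof is borrowed from Kielak \cite[\S3]{Kielak}, who used it to analyze representations of dimension less than $n(n-2)$.

\begin{proposition}\label{p:classify}
Every local module is a direct sum of copies of $\Q$, $H$ and $H^*$.
\end{proposition}

\begin{proof}
Let $V$ be local, and write $N_{ij}=\rho_{ij}-1$ and $N'_{ij}=\lambda_{ij}-1$.

\medskip
\noindent\textbf{Step 1: $N_{ij}^2=0$.}
The centralizer $Z$ of $\rho_{12}$ in $\sout$ acts on $N_{12}V$; let $Z_0\lhd Z$ be the kernel of this action. By locality, $Z_0$ contains $\G_{\{3,\dots,n\}}$. For distinct $i,k\ge3$ we have $\rho_{k2}\in Z$, so by (R2)
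$$\rho_{i2}=\rho_{ik}^{-1}\rho_{k2}\rho_{ik}\rho_{k2}^{-1}\in Z_0 .$$
In the same way $\lambda_{i2}\in Z_0$ for $i\ge3$. Since $\lambda_{13}\in Z$, we also have $\lambda_{12}=\lambda_{13}^{-1}\lambda_{32}\lambda_{13}\lambda_{32}^{-1}\in Z_0$. Now (R4) gives $\rho_{12}\in Z_0$, that is, $N_{12}^2=0$.

As all transvections are conjugate, $N_{ij}=\log\rho_{ij}$ and $N'_{ij}=\log\lambda_{ij}$ for all $i\neq j$. The factors in (R4) commute, so taking logarithms gives
\begin{equation}\label{e:sum}
\sum_{i\ne2}(N_{i2}-N'_{i2})=0 .
\end{equation}

\medskip
\noindent\textbf{Step 2: The eigenspaces of the sign changes.}
Let $D\cong(\Z/2)^{n-1}$ be the group generated by the $\e_i\e_j$. Its characters are given by $\chi_I(\e_i\e_j)=(-1)^{|I\cap\{i,j\}|}$, where $I\subset\{1,\dots,n\}$ and complementary sets give the same character. If $2\le|I|\le n-2$, then there are distinct indices $i,k\in I$ and $j,l\notin I$, and $(\e_i\e_j-1)(\e_k\e_l-1)$ acts as multiplication by $4$ on the $\chi_I$-eigenspace. By locality, this eigenspace is zero. Hence
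$$V=E_0\oplus E_1\oplus\dots\oplus E_n,$$
where $D$ acts trivially on $E_0$ and by $\chi_{\{k\}}$ on $E_k$ for $k\ge1$. Let $\pi_0,\dots,\pi_n$ be the projections.

If $i,j,k,l\ge1$ are distinct, then $\e_k\e_l-1$ acts as $-2$ on $E_k$, so locality gives $N_{ij}\pi_k=\pi_kN_{ij}=0$, and likewise for $N'_{ij}$. By (R3), $N_{ij}$ anticommutes with $\e_j\e_l$. Therefore
\begin{equation}\label{e:shape}
N_{ij}(E_0\oplus E_i)\subset E_j,\qquad N_{ij}E_j\subset E_0\oplus E_i,\qquad N_{ij}E_k=0\ \ (k\ne0,i,j).
\end{equation}

\medskip
\noindent\textbf{Step 3: $N_{ij}\pi_0=\pi_0N_{ij}=0$.}
For $i\ne2$ put $\beta_i=N_{i2}\pi_0$. Its image lies in $E_2$. Conjugating by $\e_i\e_2$ gives $N'_{i2}\pi_0=-\beta_i$, so \eqref{e:sum} implies that $\sum_{i\ne2}\beta_i=0$.

Fix distinct $j,k\ne2$. We claim that $\beta_iN_{jk}=0$ for every $i\ne2$. If $i\notin\{j,k\}$, then $N_{i2}$ kills $E_j$ and $E_k$, while $N_{jk}V\subset E_0\oplus E_j\oplus E_k$. So $\beta_iN_{jk}=N_{i2}N_{jk}$, which is zero by locality.

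Next let $i=k$. By \eqref{e:shape}, $\pi_0N_{jk}$ vanishes on every summand other than $E_k$, so it suffices to consider $v\in E_k$. Relations (R1) and (R2) give $\rho_{k2}\rho_{jk}=\rho_{jk}\rho_{k2}\rho_{j2}$. Since $\pi_2\rho_{jk}=\pi_2$ and $\rho_{j2}v=v$, we get $\pi_2\rho_{k2}\rho_{jk}v=\pi_2\rho_{k2}v$, that is,
$$\pi_2(1+N_{k2})N_{jk}v=0 .$$
Now $N_{jk}v\in E_0\oplus E_j$ and $N_{k2}$ kills $E_j$, so the left side equals $\beta_kN_{jk}v$. This settles the case $i=k$. The remaining case $i=j$ follows from the others because $\sum\beta_i=0$.

Let $\G=\G_{\{1,3,\dots,n\}}$. By (R3), $\G$ is generated by the $\rho_{jk}$ and $\e_j\e_k$ with $j,k\ne2$. By the claim, and because $\pi_0\e_j\e_k=\pi_0$, we have $\beta_ig=\beta_i$ for all $g\in\G$. Also $g\beta_i=\beta_i$, since $\G$ acts trivially on $E_2$. If $\sigma\in\G$ is an even permutation of the basis, then $\sigma$ commutes with $\pi_0$, and so $\beta_{\sigma(i)}=\sigma\beta_i\sigma^{-1}=\beta_i$. Thus the $\beta_i$ are all equal. Their sum is zero, so they all vanish.

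By symmetry, $N_{ij}\pi_0=0$ for all $i\ne j$. Applying this conclusion to the local module $V^*$ and transposing, we get $\pi_0N_{ij}=0$.

\medskip
\noindent\textbf{Step 4: Conclusion.}
By \eqref{e:shape} and Step 3, $N_{ij}$ maps $E_i\oplus E_j$ into itself and kills the other summands. So it commutes with $\e_i\e_j$, and $\rho_{ij}=\lambda_{ij}$ on $V$ by (R3). The elements $\rho_{ij}\lambda_{ij}^{-1}$ normally generate the kernel of $\saut\to\SL(n,\Z)$ \cite{Magnus}, so $V$ is a representation of $\SL(n,\Z)$.

For $n\ge3$, every finite-dimensional representation of $\SL(n,\Z)$ over $\Q$ agrees on a subgroup of finite index with an algebraic representation of $\SL_n$ defined over $\Q$ \cite[\S16]{BMS}. In our case elementary matrices are unipotent in both representations. A unipotent operator is determined by any of its positive powers, so the two representations agree on all of $\SL(n,\Z)$.

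Thus $V$ is a sum of irreducible algebraic representations. By Step 1 the root elements of the Lie algebra act with square zero, so each weight pairs with each coroot to give $0$ or $\pm1$. The irreducible summands are therefore exterior powers $\bigwedge^kH$ with $0\le k\le n-1$. Since $\bigwedge^kH$ contains the characters $\chi_I$ with $|I|=k$, Step 2 shows that $k\in\{0,1,n-1\}$.
\end{proof}

\section{Proof of Theorem \ref{t:rigid}}

It remains to determine the multiplicities in Proposition \ref{p:classify}. As in \cite{BV} and \cite{Kielak}, we use the symmetries of the $(n+1)$-cage, the graph in which two vertices are joined by $n+1$ edges. They form a subgroup $S_{n+1}\times\langle\Delta\rangle$ of $\out$, where $S_{n+1}$ permutes the edges and $\Delta$ reverses each of them. On $H$, the group $S_{n+1}$ acts by its standard $n$-dimensional representation $S$, and $\Delta$ acts as $-1$. The intersection of this subgroup with $\sout$ is
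$$K=\{(\sigma,\Delta^e) : \operatorname{sgn}(\sigma)=(-1)^{en}\}.$$
The character $\eta(\sigma,\Delta^e)=(-1)^e$ of $K$ is non-trivial and has kernel $B=A_{n+1}$. As $K$-modules,
$$H\cong H^*\cong S\otimes\eta .$$
We write $K_i$ and $B_i$ for the stabilizers of $i\in\{1,\dots,n+1\}$ in $K$ and $B$. Note that $K_i/B_i\to K/B$ is an isomorphism.

\begin{lemma}\label{l:alt}
Let $L$ be a subgroup of $B$. Suppose that whenever a double transposition $g$ and a $3$-cycle $h$ have disjoint supports, $L$ contains $g$ or $h$. Then $L=B$ or $L=B_i$ for some $i$.
\end{lemma}

\begin{proof}
Since $n+1\ge7$, every double transposition is disjoint from some $3$-cycle. So if $L$ contained no $3$-cycle, it would contain all double transpositions and hence be equal to $B$, which is absurd. We can therefore choose a maximal set $T$ with $|T|\ge3$ and $\Alt(T)\subset L$. Recall that if two sets of size at least three intersect, then their alternating groups generate the alternating group of their union.

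Suppose that two distinct points $i,j$ lie outside $T$, and choose distinct $t_1,t_2\in T$. There are at least three further points $x,y,z$, and we may name them so that $x$ and $y$ are both in $T$ or both outside it. Let $h=(t_1\ i\ z)$ and $g=(t_2\ j)(x\ y)$. If $h\in L$, then $L$ contains $\Alt(T\cup\{i,z\})$. If $g\in L$, then $L$ contains $\Alt(gT)$, and hence $\Alt(T\cup\{j\})$. Both conclusions contradict the maximality of $T$. So $L$ contains some $B_i$, and $B_i$ is a maximal subgroup of $B$.
\end{proof}

\begin{proposition}\label{p:graph}
Let $K$ act on a finite connected graph $X$ with no vertices of valence one, and suppose that $H_1(X;\Q)\cong(S\otimes\eta)^{\oplus p}\oplus\Q^q$ with $p\ge1$. Then $p=1$ and $q=0$.
\end{proposition}

\begin{proof}
We subdivide $X$ so that the stabilizer of each edge fixes it pointwise.

Let $g,h\in B$ be a double transposition and a $3$-cycle with disjoint supports, and let $\psi$ be a faithful complex character of $C=\langle g,h\rangle\cong\Z/6$. Call a cell of $X$ \emph{free} if its stabilizer in $C$ is trivial. The multiplicity of $\psi$ in a permutation representation of $C$ is the number of free orbits. Since $C$ has no free orbit on $\{1,\dots,n+1\}$, the character $\psi$ occurs in neither $H_1(X;\C)$ nor $H_0(X;\C)$. From the cellular chain complex we deduce that $X$ has as many free edges as free vertices.

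Every edge at a free vertex is free, and every vertex has valence at least two. Counting half-edges, we see that each free vertex has valence exactly two and each free edge has free endpoints. So the free cells form a union of components of $X$, each of which is a circle. As $X$ is connected and has genus at least $n$, there are no free cells. Thus every cell is fixed by $g$ or by $h$. By Lemma \ref{l:alt}, the stabilizer in $B$ of each cell is either $B$ or one of the $B_i$.

Let $Y$ be the fixed subgraph of $B$ and let $X_i\supset Y$ be the fixed subgraph of $B_i$. We have shown that $X$ is the union of the $X_i$, and any two of them intersect in $Y$. The group $K$ preserves $Y$ and permutes the $X_i$ transitively. Since $X$ is connected, $Y$ is non-empty. From now on homology has rational coefficients. The $K$-module $H_1(X,Y)=\bigoplus_iH_1(X_i,Y)$ is induced from the $K_1$-module $M=H_1(X_1,Y)$. As $B_1$ acts trivially on $M$, we may regard $M$ as a module for $K/B\cong K_1/B_1$, and then the induced module is $(S\oplus\Q)\otimes M$. The exact sequence of the pair $(X,Y)$ becomes
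$$0\to H_1(Y)\to(S\otimes\eta)^{\oplus p}\oplus\Q^q\to(S\otimes M)\oplus M\to\widetilde H_0(Y)\to0 .$$

The group $B$ acts trivially on $H_1(Y)$, $M$ and $\widetilde H_0(Y)$, and it acts non-trivially and absolutely irreducibly on $S$. Applying the exact functor $\mathrm{Hom}_B(S,-)$, we find that $M\cong\eta^{\oplus p}$. Taking $B$-invariants instead, we obtain an exact sequence of $K/B$-modules
$$0\to H_1(Y)\to\Q^q\to\eta^{\oplus p}\to\widetilde H_0(Y)\to0 .$$
The middle map must be zero, so $H_1(Y)\cong\Q^q$ and $\widetilde H_0(Y)\cong\eta^{\oplus p}$.

Let $\kappa\in K\smallsetminus B$. The number of components of $Y$ that $\kappa$ preserves is its trace on $H_0(Y)$, which is $1-p$. Hence $p=1$ and $\kappa$ preserves no component. The trace of $\kappa$ on $H_1(Y)$ is then zero, and this trace equals $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
By Propositions \ref{p:local} and \ref{p:classify}, the $K$-module $H_1(F_m;\Q)$ is isomorphic to $(S\otimes\eta)^{\oplus p}\oplus\Q^q$, where $m=pn+q$.

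Suppose that $p=0$. The kernel of $\outm\to\GL(m,\Z)$ is torsion-free \cite{BT}, so $\phi$ is trivial on $B$, which contains the even permutations of the basis. All of the $\rho_{ij}$ then have the same image, and (R2) shows that this image is trivial. Since the transvections are conjugate and generate $\sout$, the map $\phi$ is trivial, contrary to hypothesis.

Thus $p\ge1$. By the realization theorem \cite{Culler,Kh85,Zimmermann}, the finite subgroup $\phi(K)<\outm$ is induced by a group of automorphisms of a finite connected graph of genus $m$ with no vertices of valence one. Proposition \ref{p:graph} gives $p=1$ and $q=0$, so $m=n$.
\end{proof}

This also completes the proof of Theorem \ref{t:main}.

\section{Theorem \ref{t:covers}: Covers of small degree}

Let $N_2$ be the kernel of $F_n\to H_1(F_n;\Z/2)$. By \cite[Theorem A]{BV}, the map $\aut/N_2\to\out$ splits if and only if $n$ is even. So Theorem \ref{t:covers} follows from the next proposition.

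\begin{proposition}
If $N<F_n$ is a liftable subgroup of index $k$, where $1<k<7\cdot3^{n-4}$, then $N=N_2$.
\end{proposition}

\begin{proof}
Let $E<\aut$ map onto $\out$, with $E\cap F_n=N$. Then $F_n$ acts transitively on the coset space $\aut/E$ with point stabilizer $N$, so this space has $k$ elements. Apply Corollary \ref{c:pm1} to the associated permutation representation. A permutation matrix with eigenvalues $\pm1$ has order at most two, so each transvection acts with order at most two. The factors in (R4) commute, so the same is true of $a_n\in F_n$.

The elements $a_i$ and $a_ia_j$ ($i\ne j$) of $F_n$ are conjugate to $a_n$ in $\aut$, so they too act with order at most two. Hence $F_n$ acts through an elementary abelian $2$-group. In a transitive action of an abelian group, the point stabilizers coincide with the kernel. Thus $N$ is the kernel of the action of $F_n$; it contains $N_2$ and is normal in $\aut$. So $N/N_2$ is a proper $\GL(n,\Z/2)$-invariant subspace of $H_1(F_n;\Z/2)$, and is therefore zero.
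\end{proof}

\end{document}
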